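\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Cb}{\overline{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cp}{\operatorname{cap}}

\title[Best rational approximants on several intervals]
{Asymptotics of best rational approximants on several intervals for functions with dense branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $n$-th root asymptotics of the minimum deviation and of the error, and the limit distribution of the poles, are determined for best rational approximants on several intervals and on more general compact sets. The approximated function is only required to have a continuation along almost every Brownian path. This admits all solutions of algebraic differential equations of first order. The same method solves Kolchin's problem on Roth's theorem for the analytic solutions of every equation $f'=A(z,f)$ with rational $A$.
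\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\C$ be compact, the model case being a system of finitely many intervals, and let $f$ be holomorphic in a neighborhood of $E$. On different intervals $f$ may be given by unrelated analytic functions. We study the minimum deviation
\[
\rho_n=\inf\{\|f-r\|_E:\ r\text{ rational},\ \deg r\le n\}
\]
in the maximum norm, and the rational functions which attain it asymptotically.

Chebyshev's problem on several intervals, in which all poles are kept at infinity, is well understood. Widom \cite{Wid} found the minimum deviation. Peherstorfer \cite{Peh} represented the weighted minimal polynomials by Green's functions along non-degenerate subsequences, and the unweighted case was completed in \cite{CSZ}. If the poles are free, the domain whose Green's function enters the answer is itself unknown. It has to be cut out of the Riemann surface of $f$.

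Write $\cD(\varphi)=\frac1{2\pi}\int|\nabla\varphi|^2$. For an open set $G\supset E$ let $\cp(E,G)$ be the infimum of $\cD(\varphi)$ over the continuous $\varphi\in W^{1,2}$ which have compact support in $G$ and equal $1$ on $E$. Put
\[
C=\inf\{\cp(E,G):\ f\text{ has a single-valued meromorphic extension to }G\subset\Cb\}.
\]
By the theorem of Parfenov \cite{Par} and Prokhorov \cite{Pro}, every $f$ satisfies
\begin{equation}\label{PP}
\limsup_{n\to\infty}(\rho_1\rho_2\cdots\rho_n)^{1/n^2}\le e^{-1/C}.
\end{equation}
(The theorem is stated for holomorphic extensions, but deleting the poles from $G$ does not change the capacity.) The difficult part is the lower bound, which can hold only for special classes of functions. Gonchar's conjecture $\rho_n^{1/n}\to e^{-2/C}$ was proved for functions with finitely many branch points by Gonchar and Rakhmanov \cite{GR}, building on the work of Stahl \cite{St1}. Stahl's theory reaches the functions which can be continued along all paths avoiding a closed set of capacity zero, see \cite{St2} and the survey \cite{Rak}. Baratchart, Stahl and Yattselev \cite{BSY} found the behavior of the approximants and their poles when, in addition, $f$ has finitely many branches and $E$ is the complement of a Jordan domain. These results rest on a compact set of minimal capacity and on its symmetry. Even the existence of such a set is delicate, see Komlov \cite{Kom}.

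Very simple nonlinear equations lead out of this class. Take
\begin{equation}\label{example}
f'=\frac1{R(f)},\qquad R(w)=\frac1w+\frac{i}{w-1}+\frac{\sqrt2+i\sqrt3}{w+1}.
\end{equation}
A non-constant solution is the inverse of $\int R\,dw$. The periods of this integral are dense in $\C$ and $R$ has a finite zero. So the branch points of $f$ lie over a dense subset of the plane. We shall see that the position of the singularities is irrelevant. All that is needed is that a random path does not run into one.

\begin{notation}
A meromorphic germ at $a\in\Cb$ belongs to the class $\cB$ if, with probability one, it has a meromorphic continuation along the whole path $B_t$, $0\le t<\infty$, of the Brownian motion on the sphere started at $a$.

Let $X$ be the set of all meromorphic germs obtained by continuing the germs of $f$ at the points of $E$. These original germs form a compact set $\tilde E\subset X$. The surface $X$ has finitely many components, and the projection $p:X\to\Cb$ is locally conformal, since branch points are not included. The induced function on $X$ is again called $f$. We write $p^*$ and $p_*$ for pull-back and push-forward, so that $p_*\varphi(z)=\sum_{p(x)=z}\varphi(x)$ for a function $\varphi$. By $\omega$ we denote spherical area, normalized to mass one, and $\Delta$ is the Laplacian divided by $2\pi$, with values in measures.

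A function $\varphi\ge0$ on $X$ is called \emph{one-sheeted} if for almost every $z$ it is positive at no more than one point of $p^{-1}(z)$. Let $\cA$ be the set of continuous one-sheeted $\varphi\in W^{1,2}(X)$ with compact support, $0\le\varphi\le1$ and $\varphi=1$ on $\tilde E$. For such $\varphi$ the map $p$ is injective on $\{\varphi>0\}$, so $f$ is single-valued on the projection of this set. Conversely, a single-valued extension of $f$ lifts test functions to $X$. Hence
\begin{equation}\label{CA}
C=\inf_{\varphi\in\cA}\cD(\varphi).
\end{equation}
\end{notation}

\begin{thm}\label{thm1}
Suppose that the germs of $f$ at the points of $E$ belong to $\cB$. Then
\[
\lim_{n\to\infty}\rho_n^{1/n}=e^{-2/C},
\]
where the right-hand side is $0$ if $C=0$.
\end{thm}

\begin{thm}\label{thm2}
Suppose in addition that $C>0$ and that $\Cb\setminus E$ is connected. Then all minimizing sequences in \eqref{CA} converge in $L^1(X,p^*\omega)$ to the same function $h$. Let $r_n$ be any rational functions with $\deg r_n\le n$ and $\|f-r_n\|_E^{1/n}\to e^{-2/C}$. Then
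\begin{equation}\label{repr}
|f-r_n\circ p|^{1/n}\longrightarrow e^{-2h/C}
\end{equation}
in area measure on compact subsets of $X\setminus p^{-1}(E)$. Moreover, counting poles with multiplicity,
\begin{equation}\label{poles}
\frac1n\sum_{r_n(\zeta)=\infty}\delta_\zeta\longrightarrow\frac1C\,p_*(\Delta h)^+\qquad\text{weakly on }\Cb.
\end{equation}
\end{thm}

\begin{remark}
If $E$ is a system of intervals, then $C>0$ whenever $p$ is not injective. Indeed, a sequence in $\cA$ with $\cD(\varphi_j)\to0$ would tend to $1$ in $L^2_{\rm loc}(X)$, which is impossible for one-sheeted functions.

Some continuation hypothesis is necessary. For $f=\sum z^{n_k}$ with $n_{k+1}/n_k\to\infty$ and $E=[-\frac12,\frac12]$ one has $C>0$ but $\liminf\rho_n^{1/n}=0$.
\end{remark}

The next theorem shows how large the class $\cB$ is.

\begin{thm}\label{thm3}
A germ $f$ belongs to $\cB$ in each of the following cases.

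a) It can be continued along all paths avoiding a closed set of capacity zero.

b) It satisfies $F(z,f(z))=0$ with an entire function $F\not\equiv0$ of two variables. In particular, $f$ may be a local inverse of any function meromorphic in the plane.

c) It satisfies $P(f,f')=0$, where $P\ne0$ is a polynomial whose coefficients are germs of class $\cB$, for instance polynomials in $z$.
\end{thm}

Thus Theorems \ref{thm1} and \ref{thm2} apply to the solutions of all algebraic differential equations of first order. They also apply to all functions obtained by solving finitely many such equations in succession.

The factor $2$ in Theorem \ref{thm1} is also the exponent in Roth's theorem. For a rational function $r$ and $x\in X$, let $\ord_x(f-r)$ be the order of vanishing of $f-r\circ p$ at $x$; at a pole of $f$ we use the reciprocals of both functions. Pad\'e approximants give $\ord_x(f-r)\ge2\deg r$ for infinitely many $r$ if $f$ is not rational.

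\begin{thm}\label{thm4}
Let $f$ be a germ of class $\cB$ whose continuation is not single-valued, and let $x_1,\dots,x_m$ be distinct points of its Riemann surface $X$. For every $\varepsilon>0$ there is a constant $c$ such that all rational functions $r$ satisfy
\[
\sum_{j=1}^m\ord_{x_j}(f-r)\le(2+\varepsilon)\deg r+c.
\]
\end{thm}

Kolchin \cite{Kol} proved a Liouville inequality for solutions of algebraic differential equations and raised the question whether Roth's theorem holds for them. For an equation $f'=A(z,f)$ with $A$ a polynomial of degree $d\ge2$ in $f$, his exponent is $d$. The question was answered for linear equations by D.~and G.~Chudnovsky \cite{CC} and by Osgood \cite{Osg}. To our knowledge it has been open already for Abel's equation, $d=3$.

\begin{cor}\label{cor}
Let $A$ be a rational function of two variables, and let $f$ be a non-rational solution of $f'=A(z,f)$ which is meromorphic at a point $a$. For every $\varepsilon>0$ there is a constant $c$ such that all rational functions $r$ satisfy
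\[
\ord_a(f-r)\le(2+\varepsilon)\deg r+c.
\]
\end{cor}

By Theorems \ref{thm3} and \ref{thm4} the same holds for every multi-valued solution of an arbitrary algebraic equation of first order. We do not settle Kolchin's problem for divergent series or for general equations of higher order. Also, \eqref{repr} is an $n$-th root formula, and no strong asymptotics like those of \cite{Peh} are claimed.

The idea of the proofs is the following. No extremal contour and no orthogonality relation is used. We look at the limit $w$ of $-\frac1n\log|f-r_n|$ on all sheets of $X$ at once. Since $r_n$ can follow only one branch at a time, $w$ is one-sheeted. On each sheet its positive Riesz mass is dominated by one and the same measure of mass at most one. A lemma of Eremenko and Sodin \cite{ES}, from their proof of the second main theorem of value distribution theory, shows that all sheets together carry at most twice this mass. The Brownian hypothesis ensures that no flux escapes to the ideal boundary of $X$. It is stochastic completeness in the sense of \cite{Gri}, and is close to Heins' notion of a covering of type Bl \cite{Hei}. Hence the negative Riesz mass of $w$ is at most $2$, and this yields both Theorem \ref{thm1} and Theorem \ref{thm4}. The uniqueness of $h$ comes from the convexity of the energy of maps into trees, which we borrow from \cite{GS}.

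\section{Limits of the error on the Riemann surface}

Throughout this section each component of $X$ is assumed to contain a germ of class $\cB$. We shall use the following result.

\begin{lemma}[Eremenko and Sodin \cite{ES}]\label{lemES}
Let $s,s_1,\dots,s_q$, $q\ge2$, be subharmonic in a disc, with $\max(s_i,s_j)=s$ whenever $i\ne j$. Then
\[
\Delta\Bigl(\sum_{j=1}^q s_j-(q-2)s\Bigr)\ge0.
\]
\end{lemma}

Fix an increasing exhaustion of $X$ by relatively compact open sets $\Omega_k$ with smooth boundary. Let $u_k$ be the continuous function with
\[
\Delta u_k=u_k\,p^*\omega\ \text{ in }\Omega_k,\qquad u_k=1\ \text{ on }X\setminus\Omega_k.
\]

\begin{lemma}\label{lemu}
We have $0\le u_k\le1$, and $u_k$ decreases to $0$ uniformly on compact subsets of $X$.
\end{lemma}

\begin{proof}
By the maximum principle the $u_k$ lie between $0$ and $1$ and decrease. Their limit $u\ge0$ solves $\Delta u=u\,p^*\omega$ on $X$. Let $\tau_k$ be the time at which the lift of the Brownian motion, started at $x$, leaves $\Omega_k$. Then $u_k(x)$ is the expectation of $e^{-c\tau_k}$, where $c>0$ is a normalizing constant. If $x$ is a germ of class $\cB$, then $\tau_k\to\infty$ almost surely, so $u(x)=0$. By Harnack's inequality $u$ vanishes on the component of $x$. Hence $u\equiv0$, and Dini's theorem gives the uniformity.
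\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lemflux}
Let $\mu$ be a finite positive measure on $\Cb$. Let $w$ be a bounded one-sheeted function on $X$ with $\Delta w\le p^*\mu$. Then

a) $(\Delta w)^+$ has no atoms, and $p_*(\Delta w)^+\le2\mu$;

b) $(\Delta w)^-(X)\le(\Delta w)^+(X)$.
\end{lemma}

\begin{proof}
a) The distribution $p^*\mu-\Delta w$ is positive, so $\Delta w$ is a signed measure. An atom of it would make the means of $w$ over small circles unbounded.

Let $K\subset X$ be compact. Each point of $\Cb$ is the center of a disc $U$ such that $K\cap p^{-1}(U)$ is covered by finitely many disjoint open sets, each of which is mapped conformally onto $U$. On these sheets $w$ gives functions $w_1,\dots,w_q\ge0$ in $U$ with $\Delta w_j\le\mu$, and $w_iw_j=0$ almost everywhere for $i\ne j$.

Take a subharmonic function $s$ in $U$ with $\Delta s=\mu$. Then $s-w_j$ agrees almost everywhere with a subharmonic function $s_j$. For $i\ne j$ we have $\max(s_i,s_j)=s$ almost everywhere, and hence everywhere. Lemma \ref{lemES} gives
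\[
\sum_{j\in J}\Delta w_j\le2\mu\qquad\text{for every }J\subset\{1,\dots,q\},
\]
the cases where $J$ has fewer than two elements being trivial. Split $U$ into Borel sets on each of which every $\Delta w_j$ has a fixed sign, and let $J$ consist of the indices with positive sign. We obtain $\sum_j(\Delta w_j)^+\le2\mu$ in $U$. Now let $K$ exhaust $X$.

b) Let $\theta$ be a smooth convex function which vanishes on $(-\infty,\delta/2]$ and satisfies $0\le\theta'\le1$ and $\theta(y)\ge y-\delta$. Then $\psi=\theta(1-u_k)$ is smooth, has compact support in $\Omega_k$, and satisfies
\[
0\le\psi\le1,\qquad\Delta\psi\ge-u_k\,p^*\omega.
\]
Since $w\ge0$, it follows from $\int\psi\,d\Delta w=\int w\,\Delta\psi$ that
\[
\int\psi\,d(\Delta w)^-\le(\Delta w)^+(X)+\int_X w\,u_k\,p^*\omega.
\]
The set $\{w>0\}$ has $p^*\omega$-measure at most one, because $w$ is one-sheeted. So the last integral tends to $0$ as $k\to\infty$, by Lemma \ref{lemu} and dominated convergence. Let first $\delta\to0$ and then $k\to\infty$.
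\end{proof}

\begin{notation}
Let $[a,b]=|a-b|(1+|a|^2)^{-1/2}(1+|b|^2)^{-1/2}$ be the chordal distance. For rational functions $r_n$ with $\deg r_n\le n$ put
\[
v_n=-\frac1n\log[f,r_n\circ p]\ge0,\qquad\mu_n=\frac1n\,r_n^*\omega.
\]
Note that $\mu_n(\Cb)\le1$. The triangle inequality gives
\begin{equation}\label{two}
\min(v_n(x),v_n(x'))\le\frac1n\log\frac2{[f(x),f(x')]}\qquad\text{if }p(x)=p(x').
\end{equation}
Distinct points of $X$ are distinct germs. Hence a compact subset of $X$ contains only finitely many pairs $x\ne x'$ with $p(x)=p(x')$ and $f(x)=f(x')$.
\end{notation}

\begin{lemma}\label{lemlim}
Let $M>0$. Every sequence of indices has a subsequence along which $\mu_n\to\mu$ weakly, and $\min(v_n,M)\to w$ weakly in $W^{1,2}_{\rm loc}(X)$ and strongly in $L^2_{\rm loc}(X)$. Here $\mu(\Cb)\le1$, $0\le w\le M$, $w$ is one-sheeted, and $\Delta w\le p^*\mu$.
\end{lemma}

\begin{proof}
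Locally write $r_n\circ p=P/Q$ and $f=f_1/f_0$, with holomorphic pairs without common zeros. Then $v_n=s_n-b_n$, where
\[
s_n=\frac1{2n}\log\bigl((|P|^2+|Q|^2)(|f_0|^2+|f_1|^2)\bigr),\qquad b_n=\frac1n\log|Qf_1-Pf_0|.
\]
Both functions are subharmonic, with $b_n\equiv-\infty$ allowed, and
\begin{equation}\label{ds}
\Delta s_n=p^*\mu_n+\frac1n f^*\omega.
\end{equation}
The function $w_n=\min(v_n,M)=s_n-\max(b_n,s_n-M)$ is locally Lipschitz, and $\Delta w_n\le\Delta s_n$. Test this inequality with $\chi^2(M-w_n)$, where $\chi$ is smooth with compact support. The result is
\[
\int\chi^2|\nabla w_n|^2\le2M\int|\chi|\,|\nabla\chi|\,|\nabla w_n|+2\pi M\int\chi^2\Delta s_n.
\]
So $w_n$ is bounded in $W^{1,2}_{\rm loc}$, and convergent subsequences exist. The limit is one-sheeted by \eqref{two}, and $\Delta w\le p^*\mu$ by \eqref{ds}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

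For $g\ge0$ with compact support in $X$ define
\[
Tg(x)=\Bigl(g(x)-\sum_{p(x')=p(x),\ x'\ne x}g(x')\Bigr)^+=\bigl(2g-(p_*g)\circ p\bigr)^+(x).
\]
The function $Tg$ is one-sheeted, and it is continuous if $g$ is. If $g$ is already one-sheeted, then $Tg=g$ almost everywhere. On functions supported in a fixed compact set, $T$ is continuous in the norm of $W^{1,2}$, because $p_*$, the pull-back to that compact set, and the positive part are so.

\begin{lemma}\label{lemtest}
Let $t>0$, and suppose that $\limsup\|f-r_n\|_E^{1/n}\le e^{-t}$ along some sequence of indices. Let $w$ and $\mu$ be limits as in Lemma \ref{lemlim} with $M=t$. Then there are $\varphi_k\in\cA$ with $\varphi_k\to w/t$ in $L^1(X,p^*\omega)$ and
\begin{equation}\label{chain}
t\limsup_{k\to\infty}\cD(\varphi_k)\le(\Delta w)^-(X)\le(\Delta w)^+(X)\le2\mu(\Cb)\le2.
\end{equation}
\end{lemma}

\begin{proof}
Only the first inequality is not contained in Lemmas \ref{lemflux} and \ref{lemlim}. Fix $k$ so large that $\tilde E\subset\Omega_k$ and $\varepsilon_k:=\max_{\tilde E}u_k+1/k<1$. Put
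\[
g=(w-tu_k)^+.
\]
This function is one-sheeted. It lies in $W^{1,2}_0(\Omega_k)$, since $0\le g\le t(1-u_k)$.

First we estimate its energy. Denoting the bilinear form by $\cD(\cdot,\cdot)$, we have $\cD(g)=\cD(w,g)-t\cD(u_k,g)$. Approximating $g$ by smooth functions with compact support and values in $[0,t]$, we get $\cD(w,g)\le t(\Delta w)^-(X)$. Furthermore $-\cD(u_k,g)=\int g\,u_k\,p^*\omega$. Hence
\begin{equation}\label{energy}
\cD(g)\le t(\Delta w)^-(X)+t^2\int_{\{w>0\}}u_k\,p^*\omega.
\end{equation}
As $k\to\infty$, the last term tends to $0$ and $g\to w$ in $L^1(X,p^*\omega)$.

Next we replace $g$ by a continuous function. The set
\[
K=(\overline\Omega_k\cap p^{-1}(E))\setminus\tilde E
\]
is compact. Let $\Lambda\subset K$ be the finite set of points at which $f$ has the same value as at the point of $\tilde E$ with the same projection. Points have capacity zero and $g$ is bounded. So there is a Lipschitz function $0\le\eta\le1$, equal to $1$ on $\tilde E$ and to $0$ near $\Lambda$, such that $\eta g$ is within $1/k$ of $g$ in $W^{1,2}$.

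By hypothesis $\min(v_n,t)\to t$ uniformly on $\tilde E$. Therefore \eqref{two} shows that $\eta\min(v_n,t)\to0$ uniformly on $K$. By Mazur's lemma there are convex combinations $W_j$ of the functions $\min(v_n,t)$, $n\ge j$, which converge to $w$ in the norm of $W^{1,2}(\Omega_k)$. The functions
\[
g_j=T\bigl(\eta\,(W_j-tu_k)^+\bigr)
\]
are continuous, one-sheeted and supported in $\overline\Omega_k$. They converge to $T(\eta g)=\eta g$ in $W^{1,2}$. A fiber of $p$ has a bounded number of points in $\overline\Omega_k$, so they also converge to $t(1-u_k)$ uniformly on $\tilde E$. Thus for large $j$
\[
\varphi_k=\min\Bigl(1,\frac{g_j}{t(1-\varepsilon_k)}\Bigr)\in\cA.
\]
We choose $j$ so large that, in addition, $g_j$ is within $1/k$ of $\eta g$ in $W^{1,2}$. Since $\varepsilon_k\to0$, the assertion follows from \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The sequence $\rho_n$ is non-increasing. So for $C=0$ the assertion follows from \eqref{PP}. Let $C>0$. By \eqref{CA} and \eqref{chain}, every $t$ as in Lemma \ref{lemtest} satisfies $tC\le2$. Thus, with $t=2/C$,
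\begin{equation}\label{lower}
\log\rho_n+tn\ge-o(n).
\end{equation}
On the other hand, \eqref{PP} says that
\begin{equation}\label{sum}
\sum_{k=1}^n(\log\rho_k+tk)\le o(n^2).
\end{equation}
Suppose that $\log\rho_n+tn\ge\varepsilon n$ for infinitely many $n$, where $0<\varepsilon<t$. By monotonicity, $\log\rho_k+tk\ge\varepsilon n/2$ for $n-\varepsilon n/(2t)\le k\le n$. Together with \eqref{lower} this contradicts \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We begin with the existence of $h$. For $\varphi,\varphi'\in\cA$ put
\[
m=T\Bigl(\frac{\varphi+\varphi'}2\Bigr)\in\cA,\qquad d=p_*|\varphi-\varphi'|.
\]
Write $a=p_*\varphi$ and $b=p_*\varphi'$. At points where $\varphi$ and $\varphi'$ are positive on different sheets, $p_*m=|a-b|/2$ and $d=a+b$. At all other points, $p_*m=(a+b)/2$ and $d=|a-b|$. A one-sheeted function has the same energy as its push-forward. So the parallelogram law gives
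\[
\cD(m)+\tfrac14\cD(d)=\tfrac12\bigl(\cD(\varphi)+\cD(\varphi')\bigr).
\]
Since $\cD(m)\ge C$, the energy of $d$ tends to $0$ when $\cD(\varphi)$ and $\cD(\varphi')$ tend to $C$. Now $d=0$ on $E$, and $E$ has positive capacity because $C>0$. By the Poincar\'e inequality, $\int d\,\omega\to0$. This integral is the distance of $\varphi$ and $\varphi'$ in $L^1(X,p^*\omega)$. Hence all minimizing sequences converge to one function $h$.

Let $t=2/C$, and let $w,\mu$ be any limits as in Lemma \ref{lemlim} for the given $r_n$ and $M=t$. As $\cD(\varphi_k)\ge C$, equality holds throughout \eqref{chain}. In particular $(\varphi_k)$ is minimizing. In view of Lemma \ref{lemflux} a) we obtain
\begin{equation}\label{eq}
w=th,\qquad(\Delta w)^-(X)=2,\qquad p_*(\Delta w)^+=2\mu.
\end{equation}
These limits do not depend on the subsequence. Thus $\min(v_n,t)\to th$ in $L^2_{\rm loc}(X)$, and $\mu_n\to\mu=C^{-1}p_*(\Delta h)^+$.

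Next we remove the truncation. Put $H=p_*h$, and let $\chi\ge0$ be smooth with compact support in $\Cb\setminus E$. For $\varphi\in\cA$ and $\varepsilon>0$ the function $(\varphi-\varepsilon\chi\circ p)^+$ belongs to $\cA$. Therefore
\[
C\le\cD(p_*\varphi-\varepsilon\chi)=\cD(\varphi)+2\varepsilon\int p_*\varphi\,\Delta\chi+\varepsilon^2\cD(\chi).
\]
Let $\varphi$ run through a minimizing sequence and then let $\varepsilon\to0$. We find that $H$ is subharmonic in the domain $\Cb\setminus E$, where $H\le1$. Suppose that $H=1$ on a subset of this domain of positive area. Then $H=1$ almost everywhere on the sphere, so $h\in W^{1,2}_{\rm loc}$ takes only the values $0$ and $1$. It is therefore locally constant, which contradicts \eqref{eq}. Hence $h<1$ almost everywhere on $X\setminus p^{-1}(E)$, and $v_n\to th$ in measure on compact subsets of this set.

It remains to pass from the chordal to the Euclidean distance, and from $\mu_n$ to the measure $\nu_n$ on the left of \eqref{poles}. Adjoin to $X$ a copy of $\Cb$ on which $f\equiv\infty$. The proofs of Lemma \ref{lemflux} a) and Lemma \ref{lemlim} apply to the enlarged surface. On the new sheet $v_n$ is the function
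\[
v_n^\infty=\frac1{2n}\log(1+|r_n|^2),\qquad\Delta v_n^\infty=\mu_n-\nu_n.
\]
Any limit $w^\infty$ of $\min(v_n^\infty,t)$ satisfies
\[
(\Delta w^\infty)^++p_*(\Delta w)^+\le2\mu.
\]
By \eqref{eq}, $w^\infty$ is superharmonic on the sphere, and so it is constant. It vanishes almost everywhere on $\{H>0\}$, which has positive area. Hence $v_n^\infty\to0$ in measure, and \eqref{repr} follows. Finally, up to additive constants the functions $v_n^\infty$ are potentials of the measures $\mu_n-\nu_n$, whose total variations are bounded. Such potentials form a relatively compact set in $L^1(\omega)$. So $v_n^\infty\to0$ in $L^1(\omega)$, and $\mu_n-\nu_n\to0$ weakly. This proves \eqref{poles}.
\end{proof}

\section{Proof of Theorem \ref{thm4}}

Here $X$ is the connected surface formed by all continuations of the germ $f$, and $p$ is not injective. Two distinct rational functions of degree at most $n$ have contact of order at most $2n$, and $f$ is not rational. So $\ord_{x_j}(f-r)$ is bounded when $\deg r$ is bounded.

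Suppose that the theorem fails. Then there are rational functions $r_n$ of degree $n$, with $n$ running through an infinite set, such that the limits
\[
\kappa_j=\lim\frac1n\ord_{x_j}(f-r_n)\in[0,\infty]
\]
exist and $\sum\kappa_j>2$. We discard the points with $\kappa_j=0$. Distinct germs at the same point have finite contact, so the projections $a_j=p(x_j)$ of the remaining points are distinct.

Let $\lambda_n$ be the measure which has mass $\frac1n\ord_x(f-r_n)$ at each $x\in X$. In the notation of the proof of Lemma \ref{lemlim}, $\lambda_n=\Delta b_n$. Hence
\[
\Delta v_n=p^*\mu_n+\frac1nf^*\omega-\lambda_n.
\]
Let $U_n$ be the function on $\Cb$ with $\Delta U_n=\mu_n-\omega$ and $\max U_n=0$. Passing to a subsequence, we may assume that $\mu_n\to\mu$ and that $U_n$ converges in $L^1(\omega)$. The functions $U_n\circ p-v_n$ are non-positive, and their Laplacians are at least $-p^*\omega-f^*\omega$. The compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Hor} applies to them locally. Since $X$ is connected, either they tend to $-\infty$ uniformly on compact sets, or a subsequence converges in $L^1_{\rm loc}(X)$.

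In the first case $v_n\to\infty$ in measure on every compact subset of $X$. This contradicts \eqref{two}, because some disc has two sheets over it. So we may assume that $v_n\to v$ in $L^1_{\rm loc}(X)$. Then $\lambda_n$ converges to a locally finite measure $\lambda$, and
\begin{equation}\label{atom}
\Delta v=p^*\mu-\lambda,\qquad\lambda(\{x_j\})\ge\kappa_j.
\end{equation}

Put $\sigma=\sum_j\mu(\{a_j\})$. For each $M$ the function $w^M=\min(v,M)$ is the limit of $\min(v_n,M)$, so Lemmas \ref{lemlim} and \ref{lemflux} apply to it. The measure $(\Delta w^M)^+$ has no atoms, and the fibers of $p$ are countable. Therefore
\[
(\Delta w^M)^-(X)\le(\Delta w^M)^+(X)\le2(1-\sigma).
\]
As $M\to\infty$ we have $w^M\to v$ in $L^1_{\rm loc}(X)$. It follows that $-\int\chi\,d\Delta v\le2(1-\sigma)$ for every smooth $\chi$ with compact support and $0\le\chi\le1$. Let $\chi$ decrease to the characteristic function of the set of the $x_j$. By \eqref{atom},
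\[
\sum_j\kappa_j-\sigma\le2(1-\sigma).
\]
Thus $\sum\kappa_j\le2$, a contradiction. \qed

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor}}

At positive times Brownian motion almost surely avoids any given set of capacity zero, and in particular any countable set. This proves part a) of Theorem \ref{thm3}. For the other parts we need the following form of the uniqueness theorem of Luzin and Privalov.

\begin{lemma}\label{lemBM}
Let $g$ be a non-constant meromorphic germ which is continued along $B_t$ for $0\le t<\tau$, where $\tau>0$ is a stopping time. Let $c\in\Cb$. Then, almost surely, the value of $g$ does not tend to $c$ as $t\to\tau$.
\end{lemma}

\begin{proof}
By L\'evy's theorem the values of $g$ along the path form a time-changed Brownian motion on the sphere. If its total time is finite, its limit differs from $c$, because it never visits $c$ at a positive time. If its total time is infinite, it has no limit, by recurrence.
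\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that $f$ is not constant. Let $[0,\tau)$ be the maximal interval on which $f$ can be continued along $B_t$, and let $f_t$ be the value of the continuation. We work on the event $\tau<\infty$ and show that it has probability zero. Let $L\subset\Cb$ be the set of limit points of $f_t$ as $t\to\tau$. It is compact and connected. By Lemma \ref{lemBM}, almost surely $L\ne\{\infty\}$.

b) Replacing $F$ by one of its derivatives with respect to the second variable $w$, we may assume that the germ $g=F_w(z,f(z))$ is not identically zero. Almost surely $B_\tau$ is finite and is not one of the countably many $z$ with $F(z,\cdot)\equiv0$. Then $L$ is contained in the countable set formed by $\infty$ and the zeros of $F(B_\tau,\cdot)$. So $L$ is a single finite point $w_*$. By Lemma \ref{lemBM}, or trivially if $g$ is constant, $F_w(B_\tau,w_*)\ne0$ almost surely. The implicit function theorem now continues $f$ beyond $\tau$, which is impossible. A local inverse of a meromorphic function $G_1/G_0$ corresponds to $F(z,w)=G_1(w)-zG_0(w)$.

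c) Let $\mathbb K$ be the field generated over $\C$ by the coefficients of $P$. Almost surely all its elements can be continued along the whole path. If $f$ is algebraic over $\mathbb K$, its continuation is obstructed only over a countable set, and we are done. Otherwise we may take $P(w,w')$ irreducible over $\mathbb K$ and of positive degree in $w'$. Let $S\in\mathbb K[w]$ be the product of its leading coefficient and its discriminant with respect to $w'$. Then $S\ne0$, and the germ $g=S(f)$ is not identically zero.

Almost surely $B_\tau$ is finite, the continued coefficients of $P$ are holomorphic at $B_\tau$, and the polynomial $S_\tau\in\C[w]$ obtained by evaluating them there is not zero. Suppose that $L$ contains a finite point $w_*$ with $S_\tau(w_*)\ne0$. Near $(B_\tau,w_*)$ the equation splits into finitely many holomorphic equations $w'=A_i(z,w)$. By Cauchy's existence theorem there is a disc $U$ about $B_\tau$ in which all their solutions with initial data close to $(B_\tau,w_*)$ are holomorphic. Choose $t$ such that $(B_t,f_t)$ is close to this point and the path stays in $U$ from time $t$ to time $\tau$. Then $f$ can be continued beyond $\tau$, which is impossible.

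So $L$ lies in the finite set formed by $\infty$ and the zeros of $S_\tau$. It is therefore a single zero of $S_\tau$, and $g$ tends to $0$ along the path. By Lemma \ref{lemBM}, or trivially if $g$ is constant, this has probability zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm3} c), $f$ belongs to $\cB$. If its continuation is not single-valued, Theorem \ref{thm4} applies.

In the remaining case we use Malmquist's theorem \cite{Mal}: if an equation $f'=A(z,f)$ with rational $A$ has a single-valued solution which is not rational, then it is a Riccati equation. So $\alpha f'=\beta f^2+\gamma f+\delta$ with polynomials $\alpha\ne0,\beta,\gamma,\delta$, and Kolchin's argument \cite{Kol} applies. We recall it. After M\"obius transformations of $z$ and $f$ we may assume that $a=0$ and that $f$ is holomorphic at $0$. Let $r=P/Q$ be in lowest terms, with $N=\ord_0(f-r)\ge1$.

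If $r$ does not solve the equation, then
\[
\alpha(P'Q-PQ')-\beta P^2-\gamma PQ-\delta Q^2
\]
is a non-zero polynomial of degree at most $2\deg r+O(1)$. It vanishes at $0$ to order at least $N-1$, so $N\le2\deg r+O(1)$.

If $r$ solves the equation, then $N$ is the residue at $0$ of
\[
\frac{(f-r)'}{f-r}=\frac{\beta(f+r)+\gamma}{\alpha}.
\]
For $N\ge\ord_0\alpha$ this is the residue of $(2\beta f+\gamma)/\alpha$, which does not depend on $r$. So $N$ is bounded in this case.
\end{proof}

\end{document}
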